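\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Cc}{\mathscr C}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\dn}{\partial_{\mathbf n}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=3pt}
\title[Bounded continua in the cubic Dirichlet problem]{Bounded continua and Morse indices in the cubic Dirichlet problem}
\author{Claude}
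\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Motivated by the global alternative of Rabinowitz~\cite{Rab}, we study the continua of solutions of $-\Delta u=\lambda u\pm u^3$, with zero Dirichlet data, that bifurcate from the eigenvalues of the Laplacian. On an interval they are all unbounded. We show that this fails in every dimension $N\ge2$. On some smooth strictly convex domain, the continuum from the second eigenvalue is a closed curve that returns to zero at the third. We also determine which finite families of pairs of simple eigenvalues can be joined by bounded continua. The only restrictions are that the first eigenvalue is excluded and that the two indices in each pair have opposite parity. Every such family occurs on a convex domain of large dimension and, after a shift of indices, in every dimension $N\ge2$.
\end{abstract}
\maketitle

\section{Introduction}\label{Sec1}

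We study where the branches that bifurcate from zero in a semilinear Dirichlet problem can end. The global theorem of Rabinowitz~\cite{Rab} offers two possibilities and does not say which one occurs.

Throughout the paper, $\sigma\in\{1,-1\}$ is fixed. On a bounded domain $\Omega\subset\R^N$ with smooth boundary, we consider
\begin{equation}\label{Eq1.1}
\begin{cases}
-\Delta u=\lambda u+\sigma u^3&\text{in }\Omega,\\
u=0&\text{on }\partial\Omega.
\end{cases}
\end{equation}
Let $X$ be the space of continuous functions on $\overline\Omega$ that vanish on $\partial\Omega$, and let $\mathcal S$ be the closure in $\R\times X$ of the set of solutions with $u\ne0$. The Dirichlet eigenvalues, repeated according to multiplicity, are $\lambda_1<\lambda_2\le\lambda_3\le\cdots$. We write $\Cc_k$ for the connected component of $\mathcal S$ containing $(\lambda_k,0)$.

If $\lambda_k$ is simple, then $\Cc_k$ is unbounded or contains $(\lambda_j,0)$ for some $j\ne k$ \cite{Rab}. Positivity excludes the second possibility for $k=1$, and the number of zeros excludes it for all $k$ when $N=1$ \cite{CR70,Rab}. Variational methods suggest the same picture in higher dimensions. For $\sigma=-1$, for instance, they give at least $k$ pairs of nontrivial solutions at every $\lambda>\lambda_k$ \cite{Clark}. They do not place these solutions on the continua, however. As far as we know, it has remained undecided, for each $k\ge2$, whether $\Cc_k$ must be unbounded on every domain.

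We say that $\lambda_j$ and $\lambda_k$, with $j\ne k$, are \emph{joined by a loop} if both are simple and $\Cc_j=\Cc_k$ is a simple closed curve meeting the line $u=0$ only at these two eigenvalues. The first result gives a negative answer already for $k=2$ and convex domains.

\begin{theorem}[A closed branch]\label{Th1.1}
For every $N\ge2$ there is a smooth strictly convex bounded domain in $\R^N$ on which $\lambda_2$ and $\lambda_3$ are joined by a loop. In particular, $\Cc_2$ is bounded.
\end{theorem}

This raises the question of which eigenvalues can be connected. A \emph{pairing} is a finite family $\M$ of pairwise disjoint two-element sets of positive integers. It is \emph{odd} if $k-j$ is odd for every $\{j,k\}\in\M$. The second result shows that the classical obstructions, positivity and degree, are the only ones.

\begin{theorem}[Classification of pairings]\label{Th1.2}
For a pairing $\M$, the following are equivalent.
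\begin{enumerate}
\item There is a smooth bounded domain, of some dimension, such that for each $\{j,k\}\in\M$ the eigenvalues $\lambda_j,\lambda_k$ are simple and $\Cc_j$ is a bounded continuum meeting $u=0$ exactly at $\lambda_j$ and $\lambda_k$.
\item The pairing $\M$ is odd and does not contain the index $1$.
\item For every sufficiently large $N$ there is a smooth strictly convex bounded domain in $\R^N$ on which $\lambda_j$ and $\lambda_k$ are joined by a loop for each $\{j,k\}\in\M$.
\end{enumerate}
\end{theorem}

In a prescribed dimension, every odd pairing occurs higher in the spectrum.

\begin{theorem}[Fixed dimension]\label{Th1.3}
Let $N\ge2$ and let $\M$ be an odd pairing. There are an integer $j_0$ and a smooth star-shaped bounded domain in $\R^N$ on which $\lambda_{j_0+j}$ and $\lambda_{j_0+k}$ are joined by a loop for each $\{j,k\}\in\M$.
\end{theorem}

The domains depend on $\sigma$. They can be chosen so that the conclusions also hold on all smooth domains sufficiently close to them in the $\mathcal C^1$ sense. Thus bounded continua cannot be removed by passing to generic domains.

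A related viewpoint appears in the work of Sampedro~\cite{Sam} on an indefinite problem in one dimension. There the solution set is treated as a graph, and its global connections are deduced from regularity in the pair $(\lambda,u)$, parity, and the changes of a Morse index along analytic arcs. The same reasoning shows that a regular arc from $\lambda_j$ to $\lambda_k$ must climb from one Morse index to the other through an odd number of turning points (Proposition~\ref{Prop2.4}). In our construction, we first draw arcs carrying the required Morse indices, and afterwards construct a domain whose solution set contains them.

Analytic continuation of branches goes back to Dancer~\cite{Dancer}, and generic continua are described by Rynne~\cite{Rynne}. Healey and Kielh\"ofer~\cite{HK} prove unboundedness when symmetry fixes the nodal set. The second alternative is known to occur for abstract equations~\cite{Rab}, and bounded components of positive solutions occur in problems with a more general dependence on the parameter~\cite{LM}. These examples use a freedom in the equation that is absent from~\eqref{Eq1.1}, where only the domain can vary.

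Splitting a multiple eigenvalue is a classical source of secondary branches~\cite{BKR}, and the local branches at the second eigenvalue of a square are computed in~\cite{DGM}. We control the splitting by transversality, following Arnold and Colin de Verdi\`ere~\cite{CdV}. We also use the birth and death model of Cerf~\cite{Cerf} and the density argument for ridge functions of~\cite{LLPS}. Realizing finite-dimensional problems inside scalar equations is a theme of Pol\'a\v cik~\cite{Pol}, who lets the nonlinearity vary.

Section~\ref{Sec2} introduces regular arcs and a finite-dimensional reduction. Theorem~\ref{Th1.1} is proved in Section~\ref{Sec3}. Sections~\ref{Sec4} and~\ref{Sec5} prove Theorems~\ref{Th1.2} and~\ref{Th1.3}, and Section~\ref{Sec6} contains examples and questions.

\section{Regular arcs in the solution set}\label{Sec2}
To show that a continuum is bounded, we must know all the solutions near it. Regularity gives this information, and it survives the approximations made later.

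\subsection{Regular arcs and their persistence}
Let $Z$ be a Banach space and let $F(\mu,x)\in Z$ be a smooth map on an open subset of $\R\times Z$, odd in $x$, with $D_xF$ Fredholm of index zero. A zero of $F$ is \emph{regular} if the derivative in $(\mu,x)$ is onto, or equivalently has a one-dimensional kernel. This is condition (R) of~\cite{Sam}. A point $(a,0)$ is a \emph{simple bifurcation point} if the kernel of $D_xF(a,0)$ is spanned by one vector $e\neq0$ and $\partial_\mu D_xF(a,0)e$ is not in the range of $D_xF(a,0)$. Near such a point, the zeros with $x\ne0$ form two half-arcs, tangent to $\pm e$ and exchanged by $x\mapsto-x$ \cite{CR71}.

\begin{definition}\label{Def2.1}
A \emph{regular arc from $a$ to $a'$} is a compact embedded arc of zeros of $F$ whose endpoints are distinct simple bifurcation points $(a,0)$ and $(a',0)$, and whose other points are regular and have $x\ne0$.
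\end{definition}

We use three elementary facts.
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item\label{A1} Regular arcs are preserved by invertible linear changes of $x$, by rescaling $\mu$, and by replacing $\mu$ with $\mu+\beta(x)$, where $\beta$ is smooth and even and $\beta(0)=0$.
\item\label{A2} Suppose that $F=(F_1,F_2)$ depends on $(\mu,x,y)$, that $y=y(\mu,x)$ is smooth, odd in $x$ and solves $F_2=0$, and that $D_yF_2$ is invertible there. Then regular arcs and simple bifurcation points of $F_1(\mu,x,y(\mu,x))$ lift to those of $F$.
\item\label{A3} If $F=\nabla P(x)-\mu x$ on $\R^n$, the zeros with $x=r\omega\ne0$, $|\omega|=1$, correspond to the zeros of $(r,\omega)\mapsto d_\omega P(r\omega)$, and regular zeros correspond to zeros at which the derivative of this map is onto.
\end{enumerate}
Fact~\ref{A2} holds because the derivative of the reduced map is a Schur complement. Fact~\ref{A3} follows by solving the radial component of the equation for $\mu$.

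\begin{lemma}\label{Lem2.2}
Let $\Gamma$ be a regular arc and let $\Gamma^-$ be its image under $x\mapsto-x$. Then $\Gamma\cup\Gamma^-$ is a simple closed curve and a connected component of the closure of the set of zeros with $x\ne0$.
\end{lemma}
\begin{proof}
The set $\Gamma\cup\Gamma^-$ is compact and connected. It is relatively open by the implicit function theorem at the regular points and by the description of the two half-arcs at the endpoints. Hence it is a component. For the same reason, the interiors of $\Gamma$ and $\Gamma^-$ are components of the set of zeros with $x\neq0$, so they are disjoint or equal. Equality would give a continuous involution of an open interval without fixed points, which is impossible.
\end{proof}

\begin{lemma}\label{Lem2.3}
Let $Z=\R^n$ and let $F_l$ be smooth maps, odd in $x$, converging to $F$ in $\mathcal C^2_{\mathrm{loc}}$. Every simple bifurcation point of $F$ is a limit of simple bifurcation points of $F_l$. If $F$ has a regular arc from $a$ to $a'$, then for large $l$ the map $F_l$ has a regular arc whose endpoints tend to $(a,0)$ and $(a',0)$.
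\end{lemma}
\begin{proof}
For $|\omega|=1$ put $G(\mu,r,\omega)=r^{-1}F(\mu,r\omega)$. Near $r=0$ this equals $\int_0^1D_xF(\mu,sr\omega)\omega\,ds$. Thus $G$ extends across $r=0$, and the corresponding maps $G_l$ converge to $G$ in $\mathcal C^1_{\mathrm{loc}}$. The point $(a,0)$ is a simple bifurcation point exactly when $D_{(\mu,\omega)}G$ is invertible at a zero $(a,0,e)$. The implicit function theorem gives the first assertion.

A regular arc lifts to a compact arc of zeros of $G$ in $\{r\ge0\}$. Along it $DG$ is onto, and it meets $\{r=0\}$ only at its endpoints, transversally. Prolong it slightly into $\{r<0\}$ and apply the implicit function theorem in the fibers of a tubular neighborhood. This gives a $\mathcal C^1$-close arc of zeros of $G_l$ with the same properties, which projects to the required regular arc.
\end{proof}

\subsection{The Morse index along an arc}
We apply these notions to $\mathfrak F(\lambda,u)=u-(-\Delta)^{-1}(\lambda u+\sigma u^3)$, which is real analytic on $\R\times X$. Simple eigenvalues give simple bifurcation points. By Lemma~\ref{Lem2.2}, two simple eigenvalues connected by a regular arc are joined by a loop. The next result shows what such an arc must look like.

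\begin{proposition}\label{Prop2.4}
Along a regular arc of~\eqref{Eq1.1} from $\lambda_j$ to $\lambda_k$, the mass $t=\norm u_{L^2}^2$ has an odd number of turning points. This number is at least $|k-j|$ and has the parity of $k-j$.
\end{proposition}
\begin{proof}
Parametrize the interior of the arc analytically, with nonzero velocity $(\dot\lambda,\dot u)$. Since $\dot t$ is positive near the first endpoint and negative near the second, it has finitely many zeros and an odd number of sign changes.

Let $L=-\Delta-\lambda-3\sigma u^2$ and let $L^\perp$ be its compression to the orthogonal complement of $u$ in $L^2$. The Morse index of $L^\perp$ is $j-1$ near one endpoint and $k-1$ near the other. By regularity, the solutions $(\beta,v)$ of $Lv=\beta u$ are the multiples of $(\dot\lambda,\dot u)$. Hence $L^\perp$ is singular exactly when $\dot t=0$, and then its kernel is spanned by $\dot u$. At such a point $\dot\lambda\ne0$. Otherwise $\dot u$ would be orthogonal both to $u$ and to the range of $L$, contrary to regularity.

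Continue the zero eigenvalue and its eigenfunction as $\nu$ and $e$, so that $Le=\nu e+\beta u$, with $e=\dot u$ and $\beta=\dot\lambda$ at the singular point. Testing $L\dot u=\dot\lambda u$ against $e\perp u$ gives
\[
\nu\,(\dot u,e)_{L^2}=-\tfrac12\beta\,\dot t .
\]
Thus $\nu$ changes sign exactly when $\dot t$ does. The Morse index therefore jumps by one across each turning point and does not jump across any other point.
\end{proof}

\subsection{Reduction near a cluster of eigenvalues}
Functions on a domain are extended by zero to $\R^N$. Let $E\subset L^2(\R^N)$ be a finite-dimensional space of bounded functions. Let $A$ be a symmetric operator on $E$ with simple eigenvalues $a_1<\dots<a_m$ and orthonormal eigenvectors $e_1,\dots,e_m$. The associated \emph{model equation} is
\begin{equation}\label{Eq2.1}
Av=\mu v+\sigma\nabla Q(v),\qquad Q(v)=\frac14\int v^4\,dx,\qquad v\in E.
\end{equation}

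\begin{definition}\label{Def2.5}
Domains $\Omega_l$, contained in a fixed ball, \emph{realize} $(E,A)$ \emph{with offset} $j_0$ if there are positive numbers $\eps_l\to0$, a bounded sequence $\Lambda_l$ and $\gamma>0$ such that
\[
\lambda_{j_0+i}(\Omega_l)=\Lambda_l+\eps_l\bigl(a_i+o(1)\bigr)\qquad(1\le i\le m),
\]
the corresponding normalized eigenfunctions $e_{i,l}$ converge to $e_i$ in $L^2$, and all other eigenvalues lie at distance at least $\gamma$ from $\Lambda_l$.
\end{definition}

\begin{proposition}\label{Prop2.6}
Suppose that smooth domains $\Omega_l$ realize $(E,A)$ with offset $j_0$, and that~\eqref{Eq2.1} has a regular arc from $a_j$ to $a_k$. Then $\lambda_{j_0+j}(\Omega_l)$ and $\lambda_{j_0+k}(\Omega_l)$ are joined by a loop for all large $l$.
\end{proposition}
\begin{proof}
If $w\in H^1_0(\Omega_l)$ satisfies $-\Delta w=\lambda w+f$ with $\lambda$ bounded, then $-\Delta|w|\le C|w|+\norm f_\infty$ weakly in $\R^N$. The local estimate for subsolutions~\cite[Th.~8.17]{GT} gives
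\begin{equation}\label{Eq2.2}
\norm w_\infty\le C\bigl(\norm w_{L^2}+\norm f_\infty\bigr),
\end{equation}
with $C$ independent of $l$. Hence the $e_{i,l}$ are uniformly bounded and converge in $L^4$. Let $\Pi_l$ be the orthogonal projection onto their span. By~\eqref{Eq2.2} and the spectral gap, $R_l(\lambda)=(-\Delta-\lambda)^{-1}(I-\Pi_l)$ is uniformly bounded in the supremum norm for complex $\lambda$ with $|\lambda-\Lambda_l|\le\gamma/2$.

Write $\lambda=\Lambda_l+\eps_l\mu$ and $u=\eps_l^{1/2}(v_x+w)$, where $v_x=\sum_ix_ie_{i,l}$ and $\Pi_lw=0$. With $a_{i,l}=(\lambda_{j_0+i}(\Omega_l)-\Lambda_l)/\eps_l$, problem~\eqref{Eq1.1} becomes
\[
w=\sigma\eps_lR_l(\lambda)(v_x+w)^3,\qquad
(a_{i,l}-\mu)x_i-\sigma\int(v_x+w)^3e_{i,l}\,dx=0\quad(1\le i\le m).
\]
For $(\mu,x)$ in a fixed complex ball and large $l$, the right-hand side of the first equation is a contraction of $\{\norm w_\infty\le1\}$. Its fixed point is $O(\eps_l)$, holomorphic in $(\mu,x)$, odd in $x$ and real for real data. After substitution, the remaining equations converge uniformly on the complex ball to~\eqref{Eq2.1}. By the Cauchy estimates, they converge in $\mathcal C^2_{\mathrm{loc}}$. Their linear part at $x=0$ is $\diag(a_{i,l})-\mu$. Lemma~\ref{Lem2.3} and~\ref{A2} give a regular arc of~\eqref{Eq1.1} between the two stated eigenvalues, and Lemma~\ref{Lem2.2} completes the proof.
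\end{proof}

Definition~\ref{Def2.5} involves only linear spectral data, which has three useful consequences.
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item\label{R1} Dirichlet eigenvalues, and the eigenfunctions of simple eigenvalues, converge under an exhaustion by subdomains. Hence each $\Omega_l$ may be replaced by a sufficiently large smooth subdomain. This subdomain can be taken strictly convex if $\Omega_l$ is convex, and star-shaped if $\Omega_l$ is star-shaped with a continuous radial function.
\item\label{R2} If $\ell>0$ is small and fixed, the products $\Omega_l\times(0,\ell)^d$ realize a model with the same matrix and offset. Only $Q$ changes, by a positive factor, and this is removed by rescaling $v$.
\item\label{R3} Choose $\mathcal C^1$ neighborhoods of the $\Omega_l$ so small that every sequence selected from them still realizes $(E,A)$. Arguing by contradiction, Proposition~\ref{Prop2.6} applies to all smooth domains in the $l$th neighborhood when $l$ is large. This proves the stability claimed in the introduction.
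\end{enumerate}

\section{A closed branch on a convex domain}\label{Sec3}
We first find a model with two modes that has a regular arc. We then realize it near an equilateral triangle.

\subsection{A model with two modes}
For an orthonormal pair $e_1,e_2$, put $\psi=e_1+ie_2$ and
\[
q_2=\int\psi^3\overline\psi\,dx,\qquad q_4=\int\psi^4\,dx.
\]

\begin{lemma}\label{Lem3.1}
Suppose that $q_2=-\sigma\delta$ and $q_4=i\sigma\delta$ with $\delta>0$, and let $A=\diag(-2,2)$. Then~\eqref{Eq2.1} has a regular arc from $-2$ to $2$.
\end{lemma}
\begin{proof}
Write $v=r\re(e^{-i\varphi/2}\psi)$. The identity $(\re z)^4=\frac38|z|^4+\frac12\re(z^3\bar z)+\frac18\re z^4$ shows that $P(v)=\frac12(Av,v)-\sigma Q(v)$ is
\[
P=-r^2\cos\varphi+r^4\Bigl(c_0+\frac\delta8\cos\varphi-\frac\delta{32}\sin2\varphi\Bigr)
\]
for some constant $c_0$. Hence
\[
r^{-2}\partial_\varphi P=\sin\varphi-\frac{\delta r^2}{16}\bigl(2\sin\varphi+\cos2\varphi\bigr).
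\]
On $[0,\pi]$ we have $2\sin\varphi+\cos2\varphi=1+2\sin\varphi\,(1-\sin\varphi)\ge1$. Thus $\partial_\varphi P$ vanishes on the curve
\begin{equation}\label{Eq3.1}
r^2=\frac{16}\delta\,\frac{\sin\varphi}{2\sin\varphi+\cos2\varphi},\qquad0\le\varphi\le\pi,
\end{equation}
and $\partial_r\partial_\varphi P\ne0$ at its interior points. The curve leaves the origin in the direction $e_1$ and returns along $e_2$. By~\ref{A3}, it is a regular arc.
\end{proof}

\subsection{Transversality with respect to the domain}
Let $D\subset\R^2$ be a smooth bounded domain with $\lambda_2=\lambda_3<\lambda_4$. For small $h$ in a finite-dimensional subspace $\mathcal H$ of $\mathcal C^\infty(\partial D)$, let $D_h$ be obtained by moving the boundary a distance $h$ along the outer normal $\mathbf n$. The span of the second and third eigenfunctions of $D_h$ has an orthonormal basis $e_1,e_2$ depending smoothly on $h$, and the usual rules of shape differentiation apply~\cite{Henry}. With $\psi=e_1+ie_2$, set
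\[
s=\int_{D_h}\nabla\psi\cdot\nabla\psi\,dx,\qquad\Phi(h)=(s,q_2,q_4)\in\C^3 .
\]
There is no complex conjugation in $s$. If $\Lambda$ is the mean of the two eigenvalues, then
\begin{equation}\label{Eq3.2}
-\Delta\psi=\Lambda\psi+\tfrac12s\,\overline\psi .
\end{equation}

\begin{proposition}\label{Prop3.2}
There are a smooth strictly convex domain $D\subset\R^2$ and a space $\mathcal H$ such that $\Phi(0)=0$ and $D\Phi(0):\mathcal H\to\C^3$ is onto.
\end{proposition}
\begin{proof}
\emph{Step 1: the derivative at a symmetric domain.}
Put $\zeta=e^{2\pi i/3}$. Suppose that $D$ is invariant under a rotation $\mathscr R$ of order three and that $\psi\circ\mathscr R=\zeta\psi$. The integrands of $s,q_2,q_4$ are multiplied by $\zeta^2,\zeta^2,\zeta$ under $\mathscr R$, so $\Phi(0)=0$. Let $\Pi$ be the orthogonal projection onto the span of $\psi$ and $\overline\psi$. Since $q_2=q_4=0$, we have $\Pi(\psi^3)=0$, and $\Pi(\psi^2\overline\psi)$ is a multiple of $\psi$. Define $\chi_1,\chi_3$, vanishing on $\partial D$ and annihilated by $\Pi$, by
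\[
(-\Delta-\Lambda)\chi_1=(I-\Pi)(\psi^2\overline\psi),\qquad(-\Delta-\Lambda)\chi_3=\psi^3 .
\]
Primes will denote derivatives at $0$ in the direction $h$. Differentiating~\eqref{Eq3.2}, the boundary condition and the identity $\int\psi^2=0$, we obtain
\[
(-\Delta-\Lambda)\psi'=\Lambda'\psi+\tfrac12s'\,\overline\psi,\qquad
\psi'=-h\,\dn\psi\ \text{ on }\partial D,\qquad\int_D\psi\psi'=0 .
\]
Also $q_2'=\int_D(3\psi^2\overline\psi\,\psi'+\psi^3\overline{\psi'})$ and $q_4'=4\int_D\psi^3\psi'$. Green's formula, applied with $\psi$, $\chi_1$ and $\chi_3$, now gives
\[
s'=-\int_{\partial D}hg_1,\qquad q_2'=\int_{\partial D}hg_2,\qquad\overline{q_4'}=4\int_{\partial D}hg_3,
\]
where
\[
g_1=(\dn\psi)^2,\qquad g_2=3\,\dn\psi\,\dn\chi_1+\dn\overline\psi\,\dn\chi_3,\qquad g_3=\dn\overline\psi\,\dn\overline{\chi_3}.
\]
If these derivatives do not fill $\C^3$ as $h$ ranges over the real smooth functions, then $\re g=0$ for some nontrivial complex combination $g$ of $g_1,g_2,g_3$. Each $g_i$ is multiplied by $\zeta^2$ under $\mathscr R$, whereas $\overline{g_i}$ is multiplied by $\zeta$. Hence $g=-\overline g$ forces $g=0$. It therefore suffices to find $D$ for which $g_1,g_2,g_3$ are linearly independent over $\C$.

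\emph{Step 2: the equilateral triangle.}
Let $T$ have vertices $(0,0)$, $(2\pi/3,0)$ and $(\pi/3,\pi/\sqrt3)$. Its first eigenvalues are $12,28,28,48$ \cite{Pinsky}. With $\eta=\sqrt3\,y$, the function
\[
\psi=e^{4ix}\sin2\eta-e^{ix}\sin3\eta+e^{-5ix}\sin\eta
\]
solves $-\Delta\psi=28\psi$ and vanishes on the lines $\eta=0$, $\eta=3x$ and $\eta=2\pi-3x$ that bound $T$. It is therefore odd under reflection in each of them. We ignore its normalization, which only rescales the $g_i$. A rotation of $T$ about its center is the rotation by $2\pi/3$ about the origin, which fixes $\psi$, followed by the translation $x\mapsto x+2\pi/3$. Thus $\psi\circ\mathscr R=\zeta\psi$.

The trigonometric polynomials $\psi^3$ and $\psi^2\overline\psi$ are also odd under the three reflections. Consequently $\chi_3$ and $\chi_1$ are obtained from them by dividing each term $e^{ikx}\sin j\eta$ by $k^2+3j^2-28$ and discarding the terms for which this number is zero. The terms of lowest frequency in $x$ are, respectively,
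\begin{align*}
e^{-15ix}\sin^3\eta&=e^{-15ix}\bigl(\tfrac34\sin\eta-\tfrac14\sin3\eta\bigr),\\
e^{-14ix}\sin^2\eta\,\sin2\eta&=e^{-14ix}\bigl(\tfrac12\sin2\eta-\tfrac14\sin4\eta\bigr).
\end{align*}
On the side $y=0$ we get $\partial_\eta\psi=e^{-5ix}-3e^{ix}+2e^{4ix}$ and
\begin{align*}
\partial_\eta\chi_3&=c_3e^{-15ix}+\text{frequencies in }[-14,12],&c_3&=\tfrac34\bigl(\tfrac1{200}-\tfrac1{224}\bigr)>0,\\
\partial_\eta\chi_1&=c_1e^{-14ix}+\text{frequencies in }[-13,13],&c_1&=\tfrac1{180}-\tfrac1{216}>0 .
\end{align*}
The frequencies of $g_1,g_2,g_3$ therefore lie in $[-10,8]$, $[-19,17]$ and $[-16,20]$. Up to a common nonzero factor, $g_3$ has coefficient $c_3$ at frequency $20$, and $g_2$ has coefficient $3c_1+2c_3$ at frequency $-19$. Since $g_1\not\equiv0$, the three functions are linearly independent on every segment of this side.

\emph{Step 3: rounding the triangle.}
Let $d_1,d_2,d_3$ be the distances to the lines bounding $T$, and put $T_\tau=\{z\in T:d_1d_2d_3>\tau\}$ for small $\tau>0$. The Hessian of $\log(d_1d_2d_3)$ is negative definite, so $T_\tau$ is smooth with positive curvature. These domains are invariant under $\mathscr R$ and exhaust $T$ as $\tau\to0$. Near a compact segment in the interior of a side, their boundaries converge smoothly to that side.

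The Dirichlet resolvents converge in norm on $L^2$. Project $\psi$ onto the span of the second and third eigenfunctions of $T_\tau$ and normalize. The result $\psi_\tau$ satisfies $\psi_\tau\circ\mathscr R=\zeta\psi_\tau$. Hence its real and imaginary parts are orthonormal, $s=0$, and $\lambda_2=\lambda_3<\lambda_4$ on $T_\tau$. The functions $\psi_\tau,\chi_{1,\tau},\chi_{3,\tau}$ are uniformly bounded by~\eqref{Eq2.2} and converge in $L^2$ to their counterparts on $T$. By local boundary estimates, their normal derivatives converge uniformly along the segment. Thus $g_1,g_2,g_3$ remain independent for small $\tau$. Take $D=T_\tau$, and let $\mathcal H$ be a six-dimensional space that is mapped onto $\C^3$.
\end{proof}

By Proposition~\ref{Prop3.2}, $\Phi$ has a smooth local right inverse. For small fixed $\delta>0$ and $\eps\to0^+$, choose $h(\eps)$, depending continuously on $\eps\geq0$, with
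\[
\Phi(h(\eps))=(-4\eps,-\sigma\delta,i\sigma\delta).
\]
The domains $D_{h(\eps)}$ are strictly convex. By~\eqref{Eq3.2}, $e_1$ and $e_2$ are their second and third eigenfunctions, with eigenvalues $\Lambda-2\eps$ and $\Lambda+2\eps$. These domains therefore realize the model of Lemma~\ref{Lem3.1} with offset $1$. Proposition~\ref{Prop2.6} gives the loop for $N=2$. For $N\ge3$ we first apply~\ref{R2} and~\ref{R1}. This proves Theorem~\ref{Th1.1}.

\section{Prescribing the solution graph}\label{Sec4}
We now construct arcs for an arbitrary odd pairing, first for a general even potential and then for the lattice equation
\begin{equation}\label{Eq4.1}
Av+\sigma v^3=\mu v,\qquad v\in\R^m.
\end{equation}
Here $A$ is a symmetric matrix, and powers of vectors are taken componentwise. Throughout the section, $\M$ is an odd pairing with indices in $\{1,\dots,n\}$, where $n\ge3$, and $A_0=\diag(1,2,\dots,n)$.

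\subsection{Arcs with prescribed Morse indices}
Proposition~\ref{Prop2.4} calls for at least $k-j$ turning points on an arc from the $j$th to the $k$th eigenvalue. We use exactly this number and raise the Morse index by one at each of them.

\begin{lemma}\label{Lem4.1}
There is an even function $P\in\mathcal C^\infty(\R^n)$, equal to $\frac12A_0x\cdot x$ near the origin, such that $\nabla P(x)=\mu x$ has a regular arc from $j$ to $k$ for every $\{j,k\}\in\M$.
\end{lemma}
\begin{proof}
Let $M$ be the real projective space of dimension $n-1$. We take $P(r\omega)=r^2f(r,[\omega])$, where $f$ is smooth on $(0,\infty)\times M$ and equals $f_0=\frac12A_0\omega\cdot\omega$ for $r\le1$. The $j$th coordinate axis is a nondegenerate critical point $b_j\in M$ of $f_0$, with Morse index $j-1$. By~\ref{A3}, we need arcs of regular zeros of $d_\omega f$ connecting the segments $(0,1]\times\{b_j\}$ and $(0,1]\times\{b_k\}$. This is a condition on $f$ near the arcs only.

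Fix a pair with $j<k$. For $j\le i\le k-1$ choose a point $p_i\in M$, all these points being distinct as $i$ and the pair vary. Put $r_i=4$ if $i-j$ is even and $r_i=2$ if $i-j$ is odd. In coordinates $(y,y')\in\R\times\R^{n-2}$ centered at $p_i$, define $f$ near $(r_i,p_i)$ by
\[
f=\tfrac13y^3+(-1)^{i-j}(r-r_i)\,y+B_i(y'),
\]
where $B_i$ is a nondegenerate quadratic form of index $i-1\le n-2$. The zeros of $d_\omega f$ are regular and form a parabola, which opens towards $r=3$. Its two half-arcs consist of nondegenerate critical points of $f(r,\cdot)$, with indices $i-1$ and $i$.

Link these pieces in order, always matching equal indices. The segment at $b_j$ is linked to the half-arc of index $j-1$ at $p_j$. The half-arc of index $i$ at $p_i$ is linked to that of index $i$ at $p_{i+1}$. The half-arc of index $k-1$ at $p_{k-1}$ is linked to the segment at $b_k$. Because $k-j$ is odd, $r_{k-1}=4$, so the last half-arc descends towards $r=1$. Thus every link can be taken to be a smooth graph $r\mapsto\omega(r)$ prolonging the two pieces that it connects. Since $\dim M\ge2$, general position makes the resulting arcs embedded and pairwise disjoint.

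The nondegenerate quadratic forms of a given index form a connected set. Along each link, choose a smooth family of such forms on $T_{\omega(r)}M$ that agrees near both ends with the Hessians already prescribed. In normal coordinates centered at $\omega(r)$, this family defines a function near the link with $\omega(r)$ as a nondegenerate critical point. Glue it to the adjacent pieces with cutoffs depending only on $r$. This changes neither the critical point nor its Hessian. Finally, use a cutoff to replace the function by $f_0$ away from the arcs. Each arc lifts to the required regular arc in $\R\times\R^n$.
\end{proof}

\subsection{The lattice equation}
A lattice site that is tied stiffly to the others produces a nonpolynomial effective potential. Let $Y(z)$ be the solution of $Y+\sigma Y^3=z$ near zero, and put
\[
\Theta(z)=\tfrac12\bigl(Y(z)-z\bigr)^2+\tfrac\sigma4Y(z)^4,\qquad\text{so that}\quad\Theta'(z)=z-Y(z).
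\]
Lagrange inversion gives
\[
Y(z)=\sum_{k\ge0}\frac{(-\sigma)^k}{2k+1}\binom{3k}kz^{2k+1},\qquad|z|<\frac2{\sqrt{27}} .
\]
Thus $\Theta$ is even, vanishes to fourth order at zero, and has a nonzero coefficient of $z^{2k}$ for every $k\ge2$. Moreover, $1+3\sigma Y(z)^2>0$ for $|z|\le1/3$.

Let $\mathcal X$ be the space of even $\mathcal C^3$ functions on the ball $\{|x|\le R\}\subset\R^n$ whose Taylor polynomial of degree two at the origin is zero.

\begin{lemma}\label{Lem4.2}
The functions
\begin{equation}\label{Eq4.2}
\rho(|x|^2)+\sum_{\alpha=1}^pK_\alpha^2\,\Theta(\xi_\alpha\cdot x),
\end{equation}
where $p\ge1$, $K_\alpha>0$, $|\xi_\alpha|\le1/(3R)$ and $\rho$ is a polynomial with $\rho(0)=\rho'(0)=0$, are dense in $\mathcal X$.
\end{lemma}
\begin{proof}
These functions form a convex cone. If it is not dense, some nonzero functional $\ell\in\mathcal X^*$ is nonnegative on it. Since $\rho$ may have either sign, $\ell(|x|^{2k})=0$ for all $k\ge2$. The continuous function $g(\xi)=\ell(\Theta(\xi\cdot x))$ is nonnegative. The mean of $\Theta(\xi\cdot x)$ over a sphere $|\xi|=\text{constant}$ is a series in the powers $|x|^{2k}$, $k\ge2$, converging in $\mathcal X$. Hence $g$ has zero spherical means, and $g\equiv0$.

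Expanding $g$ in powers of $\xi$ gives $\ell((\xi\cdot x)^{2k})=0$ for all $\xi$ and all $k\ge2$. Powers of linear forms span the homogeneous polynomials. Thus $\ell$ vanishes on the polynomials in $\mathcal X$, which are dense. This is a contradiction.
\end{proof}

\begin{proposition}\label{Prop4.3}
For every sufficiently large $m$ there is a symmetric $m\times m$ matrix $A$, with simple eigenvalues $a_1<\dots<a_m$, such that~\eqref{Eq4.1} has a regular arc from $a_j$ to $a_k$ for every $\{j,k\}\in\M$.
\end{proposition}
\begin{proof}
Take $P$ from Lemma~\ref{Lem4.1}, and choose $R$ so that $|x|<R$ on its arcs. Approximate $P-\frac12A_0x\cdot x$ in $\mathcal X$ by a function~\eqref{Eq4.2}. The arcs persist by Lemma~\ref{Lem2.3}, and the radial term can be absorbed into the parameter by~\ref{A1}. Hence
\begin{equation}\label{Eq4.3}
A_0x+\sum_{\alpha}K_\alpha^2\,\Theta'(\xi_\alpha\cdot x)\,\xi_\alpha=\nu x
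\end{equation}
has a regular arc from $\nu=j$ to $\nu=k$ for every $\{j,k\}\in\M$.

Given a large $m$, put $J=\lfloor(m-p)/n\rfloor$ and $\eps=J^{-1/8}$. Let $U:\R^n\to\R^{m-p}$ be the isometry that repeats each coordinate $J$ times, divides by $\sqrt J$, and fills any remaining places with zeros. Every $v\in\R^m$ has a unique representation
\[
v=(\eps^{-1}Ux+z,\ y),\qquad x\in\R^n,\quad z\perp U\R^n,\quad y\in\R^p .
\]
Define $A$ by its quadratic form,
\begin{equation}\label{Eq4.4}
Av\cdot v=A_0x\cdot x+|z|^2+\sum_\alpha K_\alpha\bigl(y_\alpha-K_\alpha^{1/2}\xi_\alpha\cdot x\bigr)^2,
\end{equation}
and write $\mu=\eps^2\nu$.

Since $(Ux)^3=J^{-1}U(x^3)$, the $z$ component of~\eqref{Eq4.1} is satisfied by $z=0$. For bounded $(\nu,x)$, its derivative in $z$ is $I+O(\eps^2+\eps^{-2}J^{-1})$, which is invertible for large $m$. By~\ref{A2} we may set $z=0$. The remaining equations are
\begin{align*}
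A_0x-\sum_\alpha K_\alpha^{3/2}\bigl(y_\alpha-K_\alpha^{1/2}\xi_\alpha\cdot x\bigr)\xi_\alpha+\sigma J^{-1/2}x^3&=\nu x,\\
K_\alpha\bigl(y_\alpha-K_\alpha^{1/2}\xi_\alpha\cdot x\bigr)+\sigma y_\alpha^3&=\eps^2\nu y_\alpha\qquad(1\le\alpha\le p).
\end{align*}
As $m\to\infty$, they converge in $\mathcal C^2_{\mathrm{loc}}(\R\times\R^{n+p})$ to the system without the terms $\sigma J^{-1/2}x^3$ and $\eps^2\nu y_\alpha$. In the limit system, the second line is solved by $y_\alpha=K_\alpha^{1/2}Y(\xi_\alpha\cdot x)$, where its derivative in $y$ is invertible. Substitution into the first line gives~\eqref{Eq4.3}. By~\ref{A2} and Lemma~\ref{Lem2.3}, equation~\eqref{Eq4.1} has the desired arcs for large $m$, and $A$ has simple eigenvalues $\eps^2(i+o(1))$ for $1\le i\le n$.

On the subspace $x=0$, which has codimension $n$, the form~\eqref{Eq4.4} is at least $\min\{1,K_1,\dots,K_p\}\,|v|^2$. The min--max principle shows that the $n$ eigenvalues just found are the lowest ones. Thus the arcs have the stated endpoints. For fixed $m$, a small perturbation makes all eigenvalues of $A$ simple and preserves the arcs by Lemma~\ref{Lem2.3}.
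\end{proof}

\section{Realization near cubes and squares}\label{Sec5}
It remains to obtain~\eqref{Eq4.1} as a model equation. Suppose that $E$ has an orthonormal basis $\psi_1,\dots,\psi_m$ such that, for some $c>0$,
\begin{equation}\label{Eq5.1}
\int\psi_i^4=c,\qquad\int\psi_i^2\psi_j^2=\tfrac49c\quad(i\ne j),
\end{equation}
and all other integrals of products of four basis functions vanish. In these coordinates $4Q(v)=c\bigl(\frac43|v|^4-\frac13\sum_iv_i^4\bigr)$, and~\eqref{Eq2.1} reads
\[
Av+\frac{\sigma c}3v^3=\Bigl(\mu+\frac{4\sigma c}3|v|^2\Bigr)v .
\]
By~\ref{A1}, this is equivalent to~\eqref{Eq4.1}. We therefore need an eigenspace of large dimension with these integrals, which can be split by an arbitrary matrix.

We use the following fact from analytic perturbation theory~\cite[Ch.~VII]{Kato}. If the first-order perturbation matrix on an eigenspace has simple eigenvalues, then these are the derivatives of the perturbed eigenvalues, and the perturbed eigenfunctions converge to its eigenvectors.

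\subsection{Parallelepipeds}
\begin{lemma}\label{Lem5.1}
Let $E$ be the second eigenspace of $(0,\pi)^N$, $N\geq2$. It has dimension $N$ and a basis with the integrals above. For every symmetric $A$ with simple eigenvalues, $(E,A)$ is realized with offset $1$ by parallelepipeds.
\end{lemma}
\begin{proof}
The eigenvalue is $N+3$, and an orthonormal basis is
\[
\psi_i=(2/\pi)^{N/2}\sin2x_i\prod_{j\ne i}\sin x_j .
\]
Under $x_i\mapsto\pi-x_i$, the function $\psi_i$ is odd and the others are even. Hence a product containing an odd power of some $\psi_i$ has zero integral. The identities $\int_0^\pi\sin^4kx\,dx=3\pi/8$ and $\int_0^\pi\sin^2x\sin^22x\,dx=\pi/4$ give~\eqref{Eq5.1}.

For a symmetric matrix $S$, put $\Omega_\eps=(I+\eps S)^{-1/2}(0,\pi)^N$. Pulled back to the cube, the Dirichlet form becomes $\int(|\nabla u|^2+\eps S\nabla u\cdot\nabla u)$. The first-order matrix is $A_{ij}=\int S\nabla\psi_i\cdot\nabla\psi_j$. Using the same parities and $\frac2\pi\int_0^\pi\sin2x\cos x\,dx=\frac8{3\pi}$, we find
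\[
A_{ii}=\operatorname{tr}S+3S_{ii},\qquad A_{ij}=\frac{128}{9\pi^2}S_{ij}\quad(i\ne j).
\]
The map $S\mapsto A$ is a bijection of the symmetric matrices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th1.2}]
Assume (ii), and subtract $1$ from every index of $\M$. Proposition~\ref{Prop4.3} with $m=N$, Lemma~\ref{Lem5.1}, \ref{R1} and Proposition~\ref{Prop2.6} give (iii). Clearly (iii) implies (i).

The implication from (i) to (ii) is classical. By the strong maximum principle, the solutions of one sign, together with $(\lambda_1,0)$, form an open and closed subset of $\mathcal S$. Hence the index $1$ cannot occur. On a bounded continuum, the jumps of the Leray--Schauder index of the zero solution at the eigenvalues it contains add up to zero~\cite[Sec.~3.4]{Nir}. The jump at a simple eigenvalue $\lambda_k$ is $2(-1)^k$, so $k-j$ is odd. For regular arcs this is also Proposition~\ref{Prop2.4}.
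\end{proof}

\subsection{Deformed squares}
In the plane, large multiplicities come from sums of two squares.

\begin{lemma}\label{Lem5.2}
Let $r$ be odd and let $E$ be the eigenspace of $(0,\pi)^2$ for the eigenvalue $13^r$. It has dimension $r+1$ and a basis with the integrals above. For every symmetric $A$ with simple eigenvalues, $(E,A)$ is realized, with some offset, by domains
\[
\Omega_\eps=\{0<x<\pi,\ 0<y<\pi+\eps h(x)\},\qquad h\in\mathcal C_c^\infty(0,\pi).
\]
\end{lemma}
\begin{proof}
For $0\le l\le(r-1)/2$, let $p_l$ and $q_l$ be the absolute values of the real and imaginary parts of $(3+2i)^{r-2l}$. Then $p_l^2+q_l^2\equiv0\pmod{13}$, and neither number is divisible by $13$. By unique factorization of Gaussian integers, the positive solutions $(m_i,n_i)$ of $m^2+n^2=13^r$ are the $r+1$ pairs $13^l(p_l,q_l)$ and $13^l(q_l,p_l)$.

We claim that there is no relation $\sum_i\alpha_im_i=0$ with integer coefficients and $0<\sum_i|\alpha_i|\le4$. Given one, consider the smallest $l$ that occurs in it. Division by $13^l$ gives $\alpha p_l+\beta q_l\equiv0\pmod{13}$ with $0<|\alpha|+|\beta|\le4$. Since $q_l^2\equiv-p_l^2\not\equiv0$, it follows that $13$ divides $\alpha^2+\beta^2$. This is impossible in the stated range. The claim also holds for the $n_i$, which are the same numbers in another order.

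Take $\psi_i=\frac2\pi\sin m_ix\,\sin n_iy$. By the claim, a product of four of the functions $\sin m_ix$ has zero integral unless its indices coincide in pairs. The remaining integrals give~\eqref{Eq5.1}.

By Hadamard's formula, the first-order matrix for $\Omega_\eps$ is
\[
A_{ij}=-\frac4{\pi^2}(-1)^{n_i+n_j}n_in_j\int_0^\pi h(x)\sin m_ix\,\sin m_jx\,dx .
\]
The claim shows that the top frequencies $m_i+m_j$, $i\le j$, are distinct. The products $\sin m_ix\,\sin m_jx$, $i\le j$, are therefore linearly independent, and every symmetric matrix is obtained from some $h$.
\end{proof}

Given an odd pairing, take $r$ so large that Proposition~\ref{Prop4.3} applies with $m=r+1$. For small $\eps$, the domains of Lemma~\ref{Lem5.2} and their products with cubes are star-shaped about their centers, with continuous radial functions. Applying~\ref{R2}, \ref{R1} and Proposition~\ref{Prop2.6} completes the proof of Theorem~\ref{Th1.3}.

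\section{Examples and further questions}\label{Sec6}

\subsection{Examples}
For the pairing $\{2,3\},\{4,5\},\dots,\{2n,2n+1\}$, Theorem~\ref{Th1.2} gives a convex domain on which $\Cc_1$ is the only unbounded continuum among the first $2n+1$. For $\sigma=-1$ and large $\lambda$, none of the sign-changing solutions lies on these continua.

The continuum from a simple $\lambda_2$ can close up at $\lambda_k$ for any odd $k\ge3$. If $\lambda_2$ and $\lambda_4$ are simple, they are never the only eigenvalues on a bounded continuum. Nested pairings such as $\{2,5\},\{3,4\}$ and interlaced ones such as $\{2,5\},\{3,6\},\{4,7\}$ both occur.

\subsection{Further questions}
The loops constructed here have small amplitude and join nearly equal eigenvalues. We do not know whether every pairing in Theorem~\ref{Th1.2} occurs in a fixed dimension without a shift of indices, or on convex planar domains with a shift. It also remains open whether a single smooth domain can have infinitely many bounded continua $\Cc_k$, and whether $\Cc_1$ can be the only unbounded one.

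\end{document}
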